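\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{conj*}{Conjecture}
\numberwithin{equation}{section}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ts}{ts}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Tor}{Tor}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\SU}{\mathsf{SU}}
\newcommand{\Sp}{\mathsf{Sp}}
\newcommand{\Spin}{\mathsf{Spin}}
\newcommand{\x}{\times}
\newcommand{\ox}{\otimes}
\newcommand{\In}{\subseteq}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Torus actions on compact semisimple Lie groups}
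\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The torus degree of symmetry of a compact, connected, semisimple Lie group $G$ is shown to be $2\rank(G)+2m$, where $m$ is the number of simple factors of type $D_4$. Thus a conjecture of W.-Y.\ Hsiang holds precisely for the groups without such factors. The upper bound is valid for continuous actions on any closed manifold homotopy equivalent to $G$.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{torus degree of symmetry} $\ts(M)$ of a closed, connected manifold $M$ is the largest dimension of a torus which acts continuously and effectively on $M$. If $G$ is a compact, connected, semisimple Lie group, then left and right translations by a maximal torus show that $\ts(G)\geq 2\rank(G)$.

\begin{theorem}\label{T:MAIN}
Let $G$ be a compact, connected, semisimple Lie group with exactly $m$ simple factors of type $D_4$, and let $M$ be a closed topological manifold homotopy equivalent to $G$. Then
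\[
\ts(M)\leq 2\rank(G)+2m .
\]
Moreover, if $M=G$, then equality is attained by a smooth action.
\end{theorem}

For example, $\ts(\SU(n))=2n-2$, $\ts(\Sp(n))=2n$, $\ts(E_8)=16$ and $\ts(\Spin(8))=10$. Theorem \ref{T:MAIN} decides, for every $G$, the following conjecture, which goes back to the work of W.-Y.\ Hsiang on degrees of symmetry in the 1970s (see \cite{Hs1, Hs2, Wa}).

\begin{conj*}[Hsiang]
A compact, connected, semisimple Lie group $G$ satisfies $\ts(G)=2\rank(G)$.
\end{conj*}

T.\ Watabe \cite{Wa} treated the groups $\SU(3)$ and $G_2$. For smooth actions on products of copies of $\SU(2)$, the conjecture follows from the bound $\lfloor 2n/3\rfloor$ of F.\ Galaz-Garc\'ia, M.\ Kerin and M.\ Radeschi \cite{GKR} for rationally elliptic $n$-manifolds. The failure of the conjecture in type $D_4$ is immediate from the classical diffeomorphism $\Spin(8)\cong\sph^7\x\Spin(7)$, so the content of Theorem \ref{T:MAIN} lies in the upper bound.

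This bound cannot be seen rationally. Indeed, $\SU(n)$ has the rational homotopy type of $\sph^3\x\sph^5\x\dots\x\sph^{2n-1}$, on which a torus of dimension $\frac12 n(n+1)-1$ acts effectively. The main step is to show that a large torus with a fixed point forces some of this product structure to persist in integral $K$-theory. To state this, suppose that $K^*(M)$ is an exterior algebra over $\Z$ on $r$ odd generators. The Chern character identifies the indecomposables of $K^*(M)$ with a lattice $P$ in the space $V$ of indecomposables of $H^*(M;\Q)$. A class of degree $2d-1$ is said to have \emph{weight} $d$.

\begin{theorem}\label{T:SPLIT}
Let $M$ be a closed, simply connected manifold such that $K^*(M)$ is an exterior algebra on $r$ odd generators. Suppose that a torus of dimension $s>r$ acts effectively on $M$ with a fixed point. Then there is a decomposition $V=V'\oplus V''$ of graded vector spaces such that
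\[
P=(P\cap V')\oplus(P\cap V''),
\]
and the weights $d_1,\dots,d_\rho$ of a homogeneous basis of $V''$ satisfy $d_i\geq3$ and
\[
s\leq r+\sum_{i=1}^{\rho}(d_i-2).
\]
\end{theorem}

The proof of Theorem \ref{T:SPLIT} has two steps. First, C.\ Allday's localisation theorem for rational homotopy \cite{Al1, Al2} is combined with J.\ Edmonds' matroid intersection theorem \cite{Ed}. This produces a subtorus such that every rational homotopy generator which survives restriction to the fixed-point set has an equivariant lift with constant restriction. Second, the resulting decomposition of $V$ is shown to be integral, by localisation in equivariant $K$-theory. No assumption is made on the Serre spectral sequence of the Borel fibration.

To deduce Theorem \ref{T:MAIN}, the acting torus is divided into an isotropy torus and an almost-free complement, as in \cite[Section 3]{GKR}. It then remains to find the summands of $P$ when $M$ is a Lie group. This is done using congruences between characters, together with the argument of J.\ F.\ Adams and M.\ Atiyah \cite{AA} for the Hopf invariant.

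Theorem \ref{T:MAIN} also determines the torus degree of symmetry of many biquotients. For flag manifolds, related bounds are due to V.\ Hauschild \cite{Hau}.

\begin{corollary}
Let $G$ be a compact, simply connected Lie group with no factor of type $D_4$, and let $U$ be a torus of two-sided translations acting freely on $G$. If $M$ is a closed manifold homotopy equivalent to $G/U$, then $\ts(M)\leq 2\rank(G)-\dim(U)$, with equality for $M=G/U$.
\end{corollary}

\begin{proof}
The pull-back of $G\to G/U$ is a principal $U$-bundle over $M$ whose total space $E$ is homotopy equivalent to $G$. As $M$ is simply connected, an effective action of a torus $T$ on $M$ lifts to an effective action of $T\x U$ on $E$ \cite{HY}, and Theorem \ref{T:MAIN} applies. Equality is attained by a maximal torus of two-sided translations containing $U$.
\end{proof}

Section \ref{S:PRELIM} recalls the necessary localisation theorems. The two steps in the proof of Theorem \ref{T:SPLIT} are carried out in Sections \ref{S:RAT} and \ref{S:INT}. The lattices of the simple Lie groups are analysed in Section \ref{S:LIE}, and Theorem \ref{T:MAIN} is proved in Section \ref{S:MAX}.

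\section{Preliminaries}\label{S:PRELIM}

\subsection{Group actions}
Cohomology is \v Cech cohomology with rational coefficients. For smooth actions, singular cohomology may be used throughout. Given a torus $T$, let $X_T$ denote the Borel construction of a $T$-space $X$. The ring $S_T=H^*(BT)$ is regarded as the ring of polynomials on the rational Lie algebra of $T$, and its elements of degree two are called \emph{linear forms}. Base points are always fixed by the action.

The following standard facts will be used.
\begin{enumerate}
\item[(a)] A torus action on a closed manifold has finitely many isotropy groups \cite{Fl}.
\item[(b)] If a torus acts almost freely on a closed, simply connected manifold whose rational cohomology is exterior on $r$ odd generators, then its dimension is at most $r$ \cite{AH}.
\item[(c)] If $X$ is a compact $T$-space and $H\In T$ is a subtorus, then $H^*_T(X)\to H^*_T(X^H)$ becomes an isomorphism after inverting the linear forms which do not vanish on the Lie algebra of $H$ \cite[Chap.\ 3]{AP}.
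\item[(d)] If a circle $C$ acts on a compact space $X$, then $H^*(X/C,X^C)\cong H^*_C(X,X^C)$ \cite[Chap.\ 3]{AP}. Consequently, a class in $H^*_C(X)$ whose restriction to $X^C$ lies in $1\ox H^*(X^C)$ is pulled back from $X/C$.
\item[(e)] In the situation of (d), write $R(C)=\Z[\chi^{\pm1}]$. Every element of the kernel or cokernel of $K^*_C(X)\to K^*_C(X^C)$ is annihilated by an \emph{Euler class}, that is, by a product of elements $1-\chi^j$ with $j\geq1$ (see \cite{Se} and \cite[III.3]{tD}).
\end{enumerate}
Recall also that the Chern character is a rational isomorphism for all compact spaces.

\subsection{Rational homotopy theory}
Let $A$ denote the Alexander--Spanier version of Sullivan's commutative cochain functor (see \cite{Al2, AP}). For a compact, connected space $X$, let $(\wedge V_X,d)$ be the minimal model of $A(X)$. Generators of degree one are allowed.

If $X$ is a pointed $T$-space, the base point gives a section of $X_T\to BT$, and
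\[
\mathcal O_T(X)=\Tor^{A(X_T)}\bigl(A(BT),A(BT)\bigr)
\]
is an augmented $S_T$-algebra. Let $Q_T(X)$ be its module of indecomposables, with degrees raised by one. It is natural in both $X$ and $T$. The suspension $\wt H^{*+1}_T(X)\to\mathcal O^*_T(X)$ induces a natural $S_T$-linear map
\[
\ell:\wt H^*_T(X)\to Q_T(X).
\]
The next lemma is a form of Allday's theorem \cite{Al1, Al2}; see also \cite[Section 4.1]{AP}. The short argument is recalled for convenience.

\begin{lem}\label{L:ALLDAY}
Let $X$ be a compact, connected, pointed $T$-space.
\begin{enumerate}
\item If the action is trivial, then $Q_T(X)=S_T\ox V_X$.
\end{enumerate}
Suppose now that $V_X$ has dimension $r<\infty$ and lies in odd degrees.
\begin{enumerate}\setcounter{enumi}{1}
\item The module $Q_T(X)$ is free of rank $r$, and every homomorphism of tori $T'\to T$ induces an isomorphism $S_{T'}\ox_{S_T}Q_T(X)\cong Q_{T'}(X)$.
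\item For each subtorus $H$, the set $X^H$ is connected, and $V_{X^H}$ has dimension $r$ and lies in odd degrees. The map $Q_T(X)\to Q_T(X^H)$ is injective, and becomes an isomorphism after inverting the linear forms which do not vanish on the Lie algebra of $H$.
\end{enumerate}
\end{lem}

\begin{proof}
The space $X_T$ has a relative model $(S_T\ox\wedge V_X,D)$. Its acyclic closure over $S_T$ computes $\mathcal O_T(X)$ as the cohomology of $S_T\ox\wedge\overline V_X$, where $\overline V_X$ is $V_X$ with degrees lowered by one. The differential of this algebra vanishes, by minimality in case (1) and by parity in case (2). This proves (1) and (2).

If $V_X$ is odd and finite dimensional, the ideal $\wt H^*_H(X)$ is nilpotent. By (c), the ring $H^*(X^H)$ then has no non-trivial idempotents, so $X^H$ is connected. As localisation commutes with $\Tor$ and with indecomposables, (c) also gives the last assertion of (3). Applied to the action of $H$ and combined with (1), it shows that $V_{X^H}$ is odd of dimension $r$. Injectivity follows from freeness.
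\end{proof}

\section{Tori with a fixed point}\label{S:RAT}

Throughout this section and the next, $M$ is a manifold as in Theorem \ref{T:SPLIT}. By the Chern character, $H^*(M)$ has $r$ odd generators and dimension $2^r$. Hence $H^*(M)=\wedge V$ and $V_M=V$.

Let $T$ be a non-trivial torus acting effectively on $M$ and fixing the base point. Set
\[
F=M^T,\quad W=V_F,\quad S=S_T,\quad Q=Q_T(M),\quad Q^H=Q_T(M^H).
\]
By Lemma \ref{L:ALLDAY}, there are inclusions $Q\In Q^H\In S\ox W$ of free modules of rank $r$. Elements of $S\ox W$ will be regarded as $W$-valued polynomials, and $W$ as the space of constants. The restriction map from $V=Q/S^+Q$ to $W$ is then induced by $x\mapsto x(0)$. Define
\[
\Pi=W\cap Q\quad\text{and}\quad\rho(T)=r-\dim\Pi .
\]
The same definition, applied to the restricted action, gives a number $\rho(H)$ for each subtorus $H$, with $\rho(\{1\})=0$.

The letter $K$ will denote subtori of codimension one in $T$, and $w_K$ a non-zero linear form vanishing on the Lie algebra of $K$. Set $U_K=W\cap Q^K$. By (a), $U_K=W$ for all but finitely many $K$. The first part of the following lemma is the analogue in homotopy of the Chang--Skjelbred Lemma \cite{CS}.

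\begin{lem}\label{L:CS}
\begin{enumerate}
\item $Q=\bigcap_KQ^K$, and hence $\Pi=\bigcap_KU_K$.
\item Let $w_K,u_2,u_3,\dots$ be a basis of the linear forms. If $x\in Q^K$ is expanded as a polynomial in the $u_i$, then all of its coefficients lie in $Q^K$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $x\in S\ox W$ in terms of a basis of $Q$. By Lemma \ref{L:ALLDAY}(3), the reduced denominators of its coordinates are products of linear forms, and they are not divisible by $w_K$ if $x\in Q^K$. This gives (1). Part (2) holds because $Q^K=S\ox_{\Q[w_K]}Q_{T/K}(M^K)$, where $Q_{T/K}(M^K)\In\Q[w_K]\ox W$.
\end{proof}

For a subtorus $H\In T$, let $\alpha(H)$ be the codimension in $W$ of $\bigcap_{K\not\supseteq H}U_K$. Thus $\alpha(T)=\rho(T)$.

\begin{lem}\label{L:ALPHA}
Every subtorus $H\In T$ satisfies $\rho(H)\leq\alpha(H)$.
\end{lem}

\begin{proof}
Set $S'=S_{T/H}\In S$, with maximal graded ideal $\mathfrak m$, and $Q'=Q_{T/H}(M^H)\In S'\ox W$. Then $Q^H=S\ox_{S'}Q'$. By Lemma \ref{L:ALLDAY}, the reduction of $Q\to Q^H$ modulo $\mathfrak m$ is the injective map
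\[
Q_H(M)\to S_H\ox V_{M^H}.
\]
Since $Q$ and $Q^H$ are free over $S'$, the module $N=Q^H/Q$ satisfies $\Tor_1^{S'}(N,\Q)=0$. Being graded and bounded below, $N$ is therefore free over $S'$.

Let $U=\bigcap_{K\not\supseteq H}U_K$. An element of $Q'\cap(S'\ox U)$ lies in $Q^K$ when $K\not\supseteq H$, by the definition of $U$. It lies in $Q^K$ when $K\supseteq H$, since then $Q^H\In Q^K$. Hence it lies in $Q$. The kernel of the map $Q'\to N$ of free $S'$-modules thus has rank at least $\dim U$, so this map has rank at most $\alpha(H)$. By considering minors, the same is true of its reduction modulo $\mathfrak m$. This reduction is the map
\[
V_{M^H}\to(S_H\ox V_{M^H})/Q_H(M),
\]
whose rank is $\rho(H)$.
\end{proof}

Call $T$ \emph{critical} if $\dim H-\rho(H)<\dim T-\rho(T)$ for every proper subtorus $H$. In that case, Lemma \ref{L:ALPHA} yields
\begin{equation}\label{E:HALL}
\alpha(H)+\codim H\geq\rho(T),\quad\text{with equality only for }H=T.
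\end{equation}

\begin{prop}\label{P:CRIT}
Suppose that $T$ is critical. Then:
\begin{enumerate}
\item $x(0)\in\Pi$ for every $x\in Q$;
\item every element of $Q$ of degree three lies in $\Pi$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $\rho=\rho(T)$. For each $K$, choose a homogeneous basis of the annihilator of $U_K$ in $W^*$, and let $\mathcal E$ be the finite set of pairs $(K,a)$ with $a$ in that basis. For $\mathcal X\In\mathcal E$, let $r_1(\mathcal X)$ be the rank of the corresponding forms $w_K$, and $r_2(\mathcal X)$ that of the corresponding functionals $a$. Edmonds' theorem \cite{Ed} states that the largest size of a subset which is independent for both rank functions is
\[
\min_{\mathcal X\In\mathcal E}\ \bigl(r_1(\mathcal X)+r_2(\mathcal E\setminus\mathcal X)\bigr).
\]
Given $\mathcal X$, let $H$ be the subtorus defined by the forms $w_K$ occurring in it. Then $r_1(\mathcal X)=\codim H$. Moreover, $r_2(\mathcal E\setminus\mathcal X)\geq\alpha(H)$, since no pair with $K\not\supseteq H$ belongs to $\mathcal X$. By \eqref{E:HALL}, there are therefore pairs $(K_1,a_1),\dots,(K_\rho,a_\rho)$ such that the forms $w_i=w_{K_i}$ are independent and the $a_i$ are independent. As each $a_i$ vanishes on $\Pi$, it follows that $\bigcap_i\ker a_i=\Pi$.

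Let $e_i$ be the degree of the part of $W$ on which $a_i$ is non-zero, and order the pairs so that $e_1\leq\dots\leq e_\rho$. Extend the $w_i$ to a basis of the linear forms. Given a homogeneous $x\in Q$, let $x_i$ be obtained from $x$ by setting $w_1=\dots=w_i=0$. It will be shown by induction that $a_1,\dots,a_i$ annihilate $x_i$.

Suppose that this holds for $i-1$. Expand $x_{i-1}$ in the variables other than $w_i$, and let
\[
y=y_0+w_iy_1+w_i^2y_2+\cdots,\qquad y_l\in W,
\]
be one of the coefficients. By Lemma \ref{L:CS}(2), $y\in Q^{K_i}$. It must be shown that $a_i(y_0)=0$, and this is clear unless $y$ has degree $e_i$. In that case, each $y_l$ with $l\geq1$ has degree less than $e_i$, so is annihilated by $a_i,\dots,a_\rho$. By the induction hypothesis it is also annihilated by $a_1,\dots,a_{i-1}$. Hence $y_l\in\Pi\In Q^{K_i}$ for $l\geq1$. Consequently $y_0\in W\cap Q^{K_i}=U_{K_i}$, and $a_i(y_0)=0$. This completes the induction, and (1) follows because $x(0)=x_\rho(0)$.

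Now let $x\in Q$ have degree three. By (1), $x-x(0)\in Q$. If this element is non-zero, write it as $\sum_{i=1}^cu_iy_i$, with independent linear forms $u_i$ and independent $y_i\in W^1$. Let $H$ be the subtorus of codimension $c\geq1$ defined by the $u_i$. If $K\not\supseteq H$, then $w_K,u_1,\dots,u_c$ are independent, and Lemma \ref{L:CS}(2) gives $y_1,\dots,y_c\in U_K$. Since $M$ is simply connected, $\Pi$ vanishes in degree one. Thus $\alpha(H)\leq\rho-c$, contradicting \eqref{E:HALL}.
\end{proof}

For a critical torus $T$, let $V'$ be the image of $\Pi$ in $V=Q/S^+Q$, and let $V''$ be the kernel of $V\to W$. By Proposition \ref{P:CRIT},
\begin{equation}\label{E:SPLIT}
V=V'\oplus V'',\qquad V'\cong\Pi,\qquad\dim V''=\rho(T),
\end{equation}
and the weights $d_i$ of $V''$ are all at least three.

\begin{lem}\label{L:DET}
If $T$ is critical, then $\dim T\leq\sum_i(d_i-1)$.
\end{lem}

\begin{proof}
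The determinant of the inclusion $Q\In S\ox W$ is, up to a constant, a product of linear forms. The number of factors is the sum of the weights of $V$ minus the sum of the weights of $W$. By \eqref{E:SPLIT}, this is at most $\sum_i(d_i-1)$.

If it were less than $\dim T$, all factors would vanish on the Lie algebra of some circle $H$. The determinant of $Q\In Q^H$ divides their product and, by Lemma \ref{L:ALLDAY}(3), has no such factor. Hence $Q=Q^H$, and $M^H\to M$ induces an isomorphism of minimal models. However, by effectiveness, $M^H$ is a proper closed subset of $M$, so has no cohomology in degree $\dim M$.
\end{proof}

\section{Integrality of the splitting}\label{S:INT}

The purpose of this section is to prove the following.

\begin{prop}\label{P:INT}
If $T$ is critical, then $P=(P\cap V')\oplus(P\cap V'')$.
\end{prop}

Classes in $H^*(M)$ need not extend to $M_T$. This difficulty disappears on the loop space $\Omega M$. On the other hand, the localisation theorems require compactness. For this reason the finite stages of the Eilenberg--Moore tower will be used.

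Let $(X,x_0)$ be a compact, pointed space, and set $x_{n+1}=x_0$. For $n\geq1$, define subsets of $X^n$ by
\begin{align*}
Y_n&=\{(x_1,\dots,x_n)\mid x_i=x_{i+1}\text{ for some }0\leq i\leq n\},\\
Z_n&=\{(x_1,\dots,x_n)\mid x_i=x_{i+1}\text{ for some }0\leq i\leq n-1\},
\end{align*}
and let $B_nX=X^n/Y_n$. Then $B_1X=X$, and $Y_n/Z_n=B_{n-1}X$ for $n\geq2$. For a cohomology theory $h$, the connecting maps of the triples $(X^n,Y_n,Z_n)$ define
\[
\wh h^{\,i}(X)=\varinjlim_n\wt h^{\,i+n}(B_nX).
\]
Denote the maps out of the first term by $\sigma_n:\wt h^{\,i+1}(X)\to\wt h^{\,i+n}(B_nX)$ and $\sigma:\wt h^{\,i+1}(X)\to\wh h^{\,i}(X)$. The construction is natural. It therefore applies to equivariant theories when a circle $C$ acts on $X$, and $(B_nX)^C=B_n(X^C)$. Evaluating a loop at times $t_1\leq\dots\leq t_n$ gives equivariant maps $\Sigma^n\Omega X\to B_nX$. With the usual signs, these induce a map $\wh h^*(X)\to\wt h^*(\Omega X)$ under which $\sigma$ becomes the cohomology suspension.

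\begin{lem}\label{L:TOWER}
Let a circle $C$ act on $M$, fixing the base point.
\begin{enumerate}
\item The maps $\wh H^*(M)\to\wt H^*(\Omega M)$ and $\wh H^*_C(M)\to\wt H^*_C(\Omega M)$ are isomorphisms.
\item $\wh K^1(M)=0$, and $\sigma$ induces an embedding $P\to\wh K^0(M)$ with torsion-free cokernel.
\end{enumerate}
\end{lem}

\begin{proof}
For $h=H$ or $h=K$, the exact sequences of the triples give a spectral sequence converging to $\wh h^*(M)$, filtered by the images of the terms of the direct system. By the K\"unneth formula, its first page is the positive part of the normalised bar complex of $h^*(M)$. For $h=H$, this is the Eilenberg--Moore spectral sequence of the path fibration (see \cite{Re} and \cite[Section 3]{DG}). As $M$ is simply connected, the first map in (1) is an isomorphism. The source and target of the second map vanish in negative degrees, so it too is an isomorphism, by the Gysin sequence and induction on the degree.

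For $h=K$, the second page is the positive part of $\Tor^{\wedge P}(\Z,\Z)$, the divided power algebra on $P$. It is torsion free and lies in even total degree. Hence the spectral sequence collapses, the first step of the filtration is $P$, and (2) follows.
\end{proof}

For $\kappa\in\wh K^0_C(M)$, let $\bar\kappa\in\wh K^0(M)$ be the underlying non-equivariant class.

\begin{lem}\label{L:DIV}
Suppose that $\kappa,\gamma\in\wh K^0_C(M)$ satisfy $e\kappa=N\gamma$, where $e$ is an Euler class and $N$ is a positive integer. Then $\bar\kappa$ is divisible by $N$.
\end{lem}

\begin{proof}
Set $\mathcal K=\wh K^0_C(M)$. By the Gysin sequence and Lemma \ref{L:TOWER}(2), multiplication by $1-\chi$ is injective on $\mathcal K$, and its cokernel embeds in the torsion-free group $\wh K^0(M)$. Let $p^a$ be a prime power dividing $N$. It follows that $1-\chi$ is also injective on $\mathcal K/p^a\mathcal K$.

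Since $e$ is non-zero modulo $p$, one has $e\equiv(1-\chi)^lf \pmod p$ for some $f\in R(C)$ with $f(1)$ prime to $p$. Then $(1-\chi)^{al}f^a$ lies in the ideal $(e,p^a)$, so annihilates the class of $\kappa$ in $\mathcal K/p^a\mathcal K$. Therefore $f^a\kappa\in p^a\mathcal K$, and $f(1)^a\bar\kappa$ is divisible by $p^a$. Hence so is $\bar\kappa$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:INT}]
By (a), there is a circle $C\In T$ with $M^C=F$. Write $S_C=\Q[t]$. By naturality, $\Pi\In Q_C(M)\In\Q[t]\ox W$.

Let $\beta\in K^1(M)$ represent $v\in P$, and write $v=v'+v''$ according to \eqref{E:SPLIT}. It must be shown that $v'\in P$. The image $y$ of $v$ in $W$ lies in $\Pi$ and, as an element of $Q_C(M)$, reduces to $v'$ modulo $t$. Set $b=\ch(\beta|_F)$, so that $\ell(b)=y$. Homogeneous components of degree $j$ will be indicated by a subscript.

By (c), for some $l$ there are classes $x_j\in\wt H^*_C(M)$ with $x_j|_F=t^lb_j$. Thus $\ell(x_j)=t^ly_j$ in $Q_C(M)$. By the Eilenberg--Moore theorem, $H^*_C(\Omega M)=\mathcal O_C(M)$. This is a Hopf algebra which is free over $\Q[t]$, with reduction $H^*(\Omega M)$ modulo $t$. The class $\sigma(x_j)$ is primitive and represents $t^ly_j$. A decomposable primitive element of $H^*(\Omega M)$ is zero \cite{MM}. Hence, if $l>0$, then $\sigma(x_j)$ is $t$ times a primitive element representing $t^{l-1}y_j$. Repeating this argument gives
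\[
\sigma(x_j)=t^lz_j,
\]
where $z_j$ is primitive and represents $y_j$. In particular, the reduction of $z_j$ modulo $t$ is $\sigma(v'_j)$.

By Lemma \ref{L:TOWER}(1), for large $n$ the $z_j$ are represented by classes in $\wt H^*_C(B_nM)$, denoted by the same letters, which satisfy $\sigma_n(x_j)=t^lz_j$. Restrict this identity to the fixed-point set $B_nF$, where multiplication by $t$ is injective. It follows that $z=\sum_jz_j$ restricts to the constant class $\sigma_n(b)$. By (d), $z$ is pulled back from the compact space $(B_nM)/C$.

Consequently, there are an integer $N>0$ and a class $\kappa\in\wt K^n((B_nM)/C)$ whose Chern character pulls back to $Nz$. The class $\kappa|_{B_nF}-N\sigma_n(\beta|_F)$ is torsion, and may be assumed to vanish after multiplying $\kappa$ and $N$ by a common integer. Regard $\kappa$ as an element of $\wt K^n_C(B_nM)$. By (e), some $\gamma_0\in\wt K^n_C(B_nM)$ restricts to $e_0\sigma_n(\beta|_F)$, where $e_0$ is an Euler class. By (e) again, $e_0\kappa-N\gamma_0$ is annihilated by an Euler class. Lemma \ref{L:DIV} now shows that $\bar\kappa$ is divisible by $N$ in $\wh K^0(M)$.

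Since $\ch(\bar\kappa)=N\sigma(v')$, the element $\sigma(v')$ of $\wh K^0(M)\ox\Q$ lies in $\wh K^0(M)$. By Lemma \ref{L:TOWER}(2), $v'\in P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:SPLIT}]
Among the subtori $H$ of the given torus for which $\dim H-\rho(H)$ is largest, let $T$ be one of least dimension. Then $\dim T-\rho(T)\geq s-r>0$, so $T$ is non-trivial and critical. By Proposition \ref{P:INT}, the decomposition \eqref{E:SPLIT} splits $P$. Finally, by Lemma \ref{L:DET},
\[
s-r\leq\dim T-\rho(T)\leq\sum_i(d_i-2).\qedhere
\]
\end{proof}

\section{Summands in the $K$-theory of a Lie group}\label{S:LIE}

Let $G$ be a compact, simply connected Lie group, and let $I$ be the augmentation ideal of the polynomial ring $R(G)$. By Hodgkin's theorem \cite{Ho}, $K^*(G)$ is an exterior algebra whose lattice of indecomposables is $P(G)=I/I^2$. The weights are the degrees of the basic invariants of the Weyl group. The Adams operation $\psi^k$ of $R(G)$ acts in weight $d$ as multiplication by $k^d$. A representation $\xi$ will be identified with the class of $\xi-\dim\xi$ in $P(G)$.

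A \emph{summand} of $L=P(G)\ox\Z_p$ will always mean a term of a decomposition $L=L'\oplus L''$ into lattices which span graded subspaces.

\begin{prop}\label{P:LIE}
Let $G$ be simple and simply connected.
\begin{enumerate}
\item A summand of $P(G)\ox\Z_2$ in which the weight $2$ does not occur is concentrated in weight $4$.
\item A summand of $P(G)\ox\Z_3$ concentrated in weight $4$ is zero, unless $G=\Spin(8)$, in which case it has rank at most one.
\end{enumerate}
\end{prop}

Two lemmas will be needed. A linear functional is said to have weight $d$ if it vanishes in all other weights.

\begin{lem}\label{L:LINK}
Let $f,f':L\to\Z_p$ have weights $2$ and $d$, and suppose that $f\equiv f'\not\equiv0\pmod p$. If the weight $2$ does not occur in $L''$, then the weight $d$ occurs in $L'$.
\end{lem}

\begin{proof}
Otherwise $f$ vanishes on $L''$ and $f'$ vanishes on $L'$, so both vanish modulo $p$.
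\end{proof}

The second lemma adapts the argument of \cite{AA}. Let $\nu$ denote the $2$-adic valuation.

\begin{lem}\label{L:HOPF}
Let $L''$ be a non-zero summand of $P(G)\ox\Z_2$ whose weights are distinct, and let $E$ be the set of these weights. Then $E$ is not of the form $\{d\}$ with $d\geq5$, nor is it contained in $\{9,12\}$, $\{12,14,18\}$ or $\{18,20,24,30\}$.
\end{lem}

\begin{proof}
Suppose otherwise. Set $d_0=\min E$ and $D=2d_0$, so that $D>\max E$. For $d\in E$, let
\[
N_d=(3^d-3^D)\prod_{d'\in E\setminus\{d\}}(3^d-3^{d'}).
\]
Recall that $\nu(3^a-1)$ is $1$ for $a$ odd, and $2+\nu(a)$ for $a$ even. It follows that $\nu(N_d)<d$ for all $d\in E$. This is clear if $E=\{d\}$, while in the other three cases $\nu(N_d)$ is at most $4$, $10$ and $17$, respectively.

For each $d\in E$, choose a surjection $g_d:L''\to\Z_2$ of weight $d$, and extend it by zero on $L'$. Write $I$ for $I\ox\Z_2$. Since $I^2/I^3$ is the symmetric square of $I/I^2$, the rule $xy\mapsto g_{d_0}(x)g_{d_0}(y)$ defines a surjection $I^2\to\Z_2$. Dividing the preimage of $L''$ in $I$ by the kernel of this surjection gives an extension
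\[
0\to\Z_2u\to J\to L''\to0
\]
of modules with Adams operations, where $\psi^ku=k^Du$. The congruence $\psi^2x\equiv x^2\pmod 2$ in $R(G)$, together with the fact that $L'$ is torsion free, yields
\begin{equation}\label{E:FROB}
\psi^2x\equiv g_{d_0}(x)^2u\pmod{2J}\quad\text{for all }x\in J.
\end{equation}

Choose a linear map $\phi:J\to\Z_2$ with $\phi(u)=1$. Over $\Q_2$, write $\phi=\phi_D+\sum_dc_dg_d$, where $\phi_D\circ\psi^k=k^D\phi_D$. Composing $\phi$ with $(\psi^3-3^D)\prod_{d'\neq d}(\psi^3-3^{d'})$ shows that $N_dc_d\in\Z_2$. Hence $\nu(c_d)>-d$, and
\[
\phi\circ\psi^2=2^D\phi+\sum_d(2^d-2^D)c_dg_d\equiv0\pmod2 .
\]
This contradicts \eqref{E:FROB}.
\end{proof}

Some explicit functionals will now be described. For the representation rings and branching rules used below, see \cite{Ad, BtD}. Let $\xi$ be the standard representation of $\SU(n)$, $\Sp(n)$, $G_2$ or $\Spin(2n+1)$. By Newton's formula, the classes $v_k=\psi^k\xi/k$, $k\geq1$, span the same subgroup of $P(G)$ as the exterior powers of $\xi$. For example, $\lambda^2\xi=(\dim\xi)v_1-v_2$. In the first three cases, the $v_k$ span $P(G)$. For $\Spin(2n+1)$, they span $P(G)$ together with the spin representation $\Delta$.

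For each weight $d$ of these groups, let $f_d$ be the rational functional of weight $d$ with $f_d(\xi)=1$. Then
\begin{equation}\label{E:FD}
f_d(v_k)=k^{d-1}\quad\text{and}\quad f_d(\Delta)=2^{n-1}\theta_d,\quad\text{where }\theta_d=\frac{(2^d-1)B_d}{d}
\end{equation}
and $B_d$ is the Bernoulli number. The second identity follows by comparing $\ch\xi=1+\sum_i2\cosh t_i$ with $\ch\Delta=2^n\exp\bigl(\sum_i\log\cosh(t_i/2)\bigr)$ modulo decomposables. By the von Staudt--Clausen theorem, $\nu(\theta_d)=-1-\nu(d)$ for even $d$. Explicitly,
\[
(\theta_2,\theta_4,\dots,\theta_{14})=\bigl(\tfrac14,\,-\tfrac18,\,\tfrac14,\,-\tfrac{17}{16},\,\tfrac{31}4,\,-\tfrac{691}8,\,\tfrac{5461}4\bigr).
\]

For $j=3,4,5,6$, the following congruence $(\mathrm C_j)$ holds on $P(\Spin(2n+1))\ox\Z_2$ whenever $n\geq j$:
\begin{align}
2f_8-7f_6-7f_4+12f_2&\equiv0\pmod{2^3},\tag{$\mathrm C_3$}\\
f_{10}-12f_8+21f_6+62f_4-72f_2&\equiv0\pmod{2^5},\tag{$\mathrm C_4$}\\
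2f_{12}-55f_{10}+396f_8-275f_6-2948f_4+2880f_2&\equiv0\pmod{2^7},\tag{$\mathrm C_5$}\\
f_{14}-52f_{12}+858f_{10}-4576f_8-1859f_6\qquad\quad&\notag\\
{}+48828f_4-43200f_2&\equiv0\pmod{2^8}.\tag{$\mathrm C_6$}
\end{align}
Indeed, substituting the $\theta_d$ shows that each left-hand side vanishes on $\Delta$. On $v_k$, it equals the integer $\binom{k+j-1}{2j-1}+4\binom{k+j}{2j+1}$ multiplied by $7!/2$, $9!/4$, $11!/2$ and $13!/4$, respectively.

The group $\Spin(2n+2)$ has the weights of $\Spin(2n+1)$ and one additional weight, namely $n+1$. For this group, $f_d$ is defined by restriction to $\Spin(2n+1)$. Its lattice is spanned by the $v_k$ and the two half-spin representations, both of which restrict to $\Delta$. Thus \eqref{E:FD} and the congruences $(\mathrm C_j)$ remain valid.

\begin{proof}[Proof of Proposition \ref{P:LIE}]
Consider first part (2). The weight $4$ occurs only for classical groups. For these, \eqref{E:FD} gives $f_4\equiv f_2\not\equiv0\pmod3$, because $k^3\equiv k$ and $\theta_4-\theta_2=-\frac38$. The weight $4$ has multiplicity two for $\Spin(8)$ and at most one otherwise, so the claim follows from Lemma \ref{L:LINK}.

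For part (1), let $L''$ be a summand in which the weight $2$ does not occur, and let $\pi$ be the projection onto it. If $G$ is $\SU(n)$, $\Sp(n)$ or $G_2$, then $f_d\equiv f_2\pmod2$ for every weight $d$. Hence $L''=0$ by Lemma \ref{L:LINK}.

Suppose next that $G$ is $\Spin(2n+1)$ or $\Spin(2n+2)$, with $n\geq3$. Since $\nu(f_d(\Delta))=n-2-\nu(d)$, the functional $f_d$ is integral and congruent to $f_2$ modulo $2$, except possibly when
\[
(n,d)\in\{(3,4),\,(4,4),\,(4,8),\,(5,8)\}.
\]
For $n=3$, the claim now follows from Lemma \ref{L:LINK}. For $n=4,5$, set $a_d=f_d(\pi\xi)$, so that $a_2=0$. If the weight $d$ has multiplicity one, then $a_d$ is $1$ or $0$ according to whether or not $d$ occurs in $L''$.
\begin{itemize}
\item If $n=4$, then $a_6=0$ by Lemma \ref{L:LINK}. Now $(\mathrm C_3)$ reads $2a_8-7a_4\equiv0\pmod8$, so $a_4=a_8=0$.
\item If $n=5$, then $a_4=a_{10}=0$ by Lemma \ref{L:LINK}. If $a_8=1$, then $(\mathrm C_3)$ gives $a_6\equiv2\pmod4$, whereas $(\mathrm C_4)$ gives $a_6\equiv0\pmod4$. Hence $a_8=0$.
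\end{itemize}
Thus, for all $n\geq4$, each of the weights $2,4,\dots,2n$ occurs in $L'$. It follows that $L''$ is either zero or of rank one and weight $n+1\geq5$. The latter is excluded by Lemma \ref{L:HOPF}.

It remains to consider the following groups, each listed with the restriction of a representation $\eta$ to a spin group. Trivial summands are omitted.
\[
\begin{array}{c|l|c|c|l}
G&\text{weights}&\dim\eta&\text{restricted to}&\text{restriction}\\ \hline
F_4&2,6,8,12&26&\Spin(9)&\xi+\Delta\\
E_6&2,5,6,8,9,12&27&\Spin(9)&\xi+\Delta\\
E_7&2,6,8,10,12,14,18&56&\Spin(11)&2\xi+\Delta\\
E_8&2,8,12,14,18,20,24,30&248&\Spin(15)&\lambda^2\xi+\xi+\Delta
\end{array}
\]
Let $\varepsilon_d$ be $1$ if the weight $d$ occurs in $L''$, and $0$ otherwise. Restriction preserves weights, and the weights of $G$ are distinct. Therefore $f_d(\pi\eta)=\varepsilon_df_d(\eta)$, and these numbers satisfy the congruences $(\mathrm C_j)$.

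For $F_4$ and $E_6$, one has $f_6(\eta)=3$ and $f_8(\eta)=-\frac{15}2$. Thus $(\mathrm C_3)$ gives $\varepsilon_8+3\varepsilon_6\equiv0\pmod8$, so $\varepsilon_6=\varepsilon_8=0$. For $E_6$, consider also the restriction of $\eta$ to $\SU(5)\In\Spin(10)$. It is $\lambda^2\xi+2\xi^*+\xi$, on which $f_5$ takes the value $-12$. On $P(\SU(5))$, the functional $f_5-6f_4+11f_3-6f_2$ is divisible by $24$, since its value on $v_k$ is $24\binom k4$. Hence $12\varepsilon_5\equiv0\pmod8$, and $\varepsilon_5=0$.

For $E_7$, the values of $f_6,f_8,f_{10}$ on $\eta$ are $6,-15,126$. Thus $(\mathrm C_4)$ gives
\[
-2\varepsilon_{10}+20\varepsilon_8-2\varepsilon_6\equiv0\pmod{32},
\]
so $\varepsilon_6=\varepsilon_8=\varepsilon_{10}=0$.

For $E_8$, one has $f_d(\eta)=16-2^{d-1}+64\theta_d$, so the values of $f_8,f_{12},f_{14}$ on $\eta$ are $-180,-7560,79200$. Thus $(\mathrm C_5)$ and $(\mathrm C_6)$ give
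\[
16\varepsilon_8-16\varepsilon_{12}\equiv0\pmod{128},\qquad
96\varepsilon_{14}+160\varepsilon_{12}+128\varepsilon_8\equiv0\pmod{256},
\]
so $\varepsilon_8=\varepsilon_{12}=\varepsilon_{14}=0$.

The weights of $L''$ therefore lie in $\{12\}$, $\{9,12\}$, $\{12,14,18\}$ and $\{18,20,24,30\}$, respectively. By Lemma \ref{L:HOPF}, $L''=0$.
\end{proof}

\section{Actions of maximal rank}\label{S:MAX}

The results of the previous sections combine to bound the dimension of an isotropy group.

\begin{thm}\label{T:ISO}
Let $G$ be a compact, simply connected Lie group of rank $r$ with exactly $m$ factors $\Spin(8)$, and let $M$ be a closed manifold homotopy equivalent to $G$. A torus acting effectively on $M$ with a fixed point has dimension at most $r+2m$.
\end{thm}

\begin{proof}
Suppose that the torus has dimension $s>r$, and let $P''=P(G)\cap V''$ be the summand given by Theorem \ref{T:SPLIT}. If $G_i$ are the simple factors of $G$, then $P(G)=\bigoplus_iP(G_i)$. The weight-preserving endomorphisms of a $\Z_p$-lattice form a finite $\Z_p$-algebra, so the Krull--Schmidt theorem holds for such lattices. Hence, for each prime $p$, the lattice $P''\ox\Z_p$ is isomorphic to a direct sum of summands, one from each $P(G_i)\ox\Z_p$.

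Taking $p=2$, Proposition \ref{P:LIE}(1) shows that $P''$ is concentrated in weight $4$. Taking $p=3$, Proposition \ref{P:LIE}(2) then shows that its rank $\rho$ is at most $m$. By Theorem \ref{T:SPLIT}, $s\leq r+2\rho\leq r+2m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:MAIN}]
Set $r=\rank(G)$, and let $T^k$ act effectively on $M$. As $\pi_1(M)$ is finite, a finite cover of $T^k$ acts effectively on the universal cover of $M$. For the upper bound, it may therefore be assumed that $M$ and $G$ are simply connected.

Let $s$ be the largest dimension of an isotropy group. By Theorem \ref{T:ISO}, $s\leq r+2m$. Since there are only finitely many isotropy groups, some subtorus of dimension $k-s$ meets each of them in a finite group, and so acts almost freely. By (b), $k-s\leq r$. Hence $k\leq2r+2m$.

For the equality, it suffices to find a smooth action of $T^{2r+2m}$ on the universal cover of $G$ which has finite kernel and commutes with translations by the centre. Such an action descends to $G$ with finite kernel. On each simple factor other than $\Spin(8)$, use two-sided translations by a maximal torus.

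For $\Spin(8)$, let $\mu:\sph^7\to\Spin(8)$ be a lift of the map which sends a unit octonion to left multiplication by it. Then $(u,g)\mapsto\mu(u)g$ is a diffeomorphism $\sph^7\x\Spin(7)\to\Spin(8)$. Moreover, $\mu(-u)=z\mu(u)$, where $z$ is a central element covering $-\mathrm{id}$. The centre of $\Spin(8)$ is generated by $z$ and the centre of $\Spin(7)$. It thus acts through the antipodal map of $\sph^7$ and central translations of $\Spin(7)$. These commute with the linear $T^4$ action on $\sph^7$ and the two-sided $T^6$ action on $\Spin(7)$, whose product is the required action of $T^{10}$.
\end{proof}

\end{document}
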